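\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\operatorname*{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\Aobj}{\mathsf{A}}
\newcommand{\Eobj}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Bicriteria Hardness of A/E-Design and Sparse Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-4em}

\begin{abstract}
We study A/E-design in $\R^d$ when the algorithm may violate the partition constraints. Bansal and Xu \cite{BX26} ruled out any useful approximation when the constraints must hold exactly, but their instances are solved by a union of two bases. We show that, for every $\eps>0$, the problem stays NP-hard within exponential factors even if the algorithm may use $d^{1-\eps}$ bases, or one base and $d-d^{\eps}$ arbitrary extra vectors. This is essentially tight, as $d$ extra vectors suffice for an $O(d^3)$-approximation.

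The result comes from an optimal hardness theorem for sparse regression over the reals: it is NP-hard to decide whether a target in $\R^d$ is a sum of at most $d^\eps$ given vectors, or lies outside the span of every $d-1$ of them. The proof is a recursive algebraic reduction from three-dimensional matching, and does not use the PCP theorem.
\end{abstract}

\section{Introduction}

An instance of experimental design consists of candidate measurements $v_1,\ldots,v_N\in\R^d$ and a family of feasible subsets of $[N]$. Performing the measurements in $S$ yields an estimate whose covariance is proportional to $M(S)^{-1}$, where $M(S):=\sum_{i\in S}v_iv_i^\top$ \cite{Puk06}. The A-design and E-design problems ask for a feasible $S$ minimizing, respectively,
\[
\Aobj(S):=\tr(M(S)^{-1}),\qquad \Eobj(S):=\lambda_{\max}(M(S)^{-1}).
\]
D-design minimizes $\det(M(S)^{-1})^{1/d}$. A singular $M(S)$ has infinite cost.

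\paragraph{Cardinality constraints.}
If any $k$ vectors may be chosen, all three objectives can be approximated. For $k=d$, the ratios $d$ and $O(d^2)$ are known for A- and E-design \cite{NST22}. The ratios tend to one as $k/d$ grows \cite{ALSW21,LZ22}.

\paragraph{Matroid constraints.}
When $S$ must be a base of a matroid, D-design has a constant-factor approximation \cite{BLSX26}. Brown, Laddha and Singh \cite{BLS24} gave an approximation scheme for E-design in fixed dimension and asked about the general case. Bansal and Xu \cite{BX26} proved that, already for partition matroids, A/E-design is NP-hard to approximate within $2^{\mathrm{poly}(d)+(1-\eps)B}$, where $B$ is the bit length of the coordinates.

The usual response to such a result is to relax the constraints, and here there is reason to hope that this works. Every part in the instances of \cite{BX26} has at most two vectors, so two bases contain the whole input. The Santa Claus problem, which is E-design with axis-parallel vectors, becomes easy once each item may be handed out twice \cite{BD05}. Kadison--Singer rounding, which handles vectors of small leverage, is now algorithmic \cite{EJ26}. One might therefore expect $O(1)$ or $O(\log d)$ bases to be enough in general.

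\paragraph{Sparse regression.}
We will see that this question leads to an older one: express a target in $\R^d$ as a linear combination of as few of $N$ given vectors as possible. Gaussian elimination finds a solution with at most $d$ vectors whenever one exists. Finding the sparsest solution is NP-hard \cite{Nat95}. The strongest inapproximability factors we know of have the form $2^{\log^{1-\delta}N}$, and assume that NP has no quasi-polynomial algorithms \cite{ABSS97,AK98,FKT15}. For related lattice and coding problems, Dinur, Kindler, Raz and Safra \cite{DKRS03} proved NP-hardness within $N^{c/\log\log N}$.

\subsection{Our results}
We show that relaxing the constraints does not help until the algorithm may add almost a full spanning set of its own choice. Below, $\mathrm{OPT}$ is the cost of the best base, and $B$ is the maximum bit length of a coordinate.

\begin{theorem}\label{thm:design}
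Fix $\eps\in(0,1)$. Unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm for A/E-design with partition constraints finds a solution of cost at most $2^{\mathrm{poly}(d)+B}\cdot\mathrm{OPT}$, even if it may return
\begin{enumerate}
\item[(a)] a union of $d^{1-\eps}$ bases, or
\item[(b)] one base together with $d-d^{\eps}$ arbitrary input vectors.
\end{enumerate}
This holds even if repeated vectors are counted with multiplicity.
\end{theorem}

Both bounds are close to the best possible.

\begin{theorem}\label{thm:alg}
For A/E-design with partition constraints, one can find in polynomial time a base and at most $d$ further vectors whose union has cost at most $16d^3\cdot\mathrm{OPT}$. In particular, $d+1$ bases suffice.
\end{theorem}

For sparse regression, we show that Gaussian elimination cannot be improved by even one vector.

\begin{theorem}\label{thm:sparse}
Fix $\eps\in(0,1)$. Given a target and $N\le d^{O_\eps(1)}$ vectors in $\Z^d$, it is NP-hard to distinguish between the following cases:
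\begin{enumerate}
\item[(a)] the target is a sum of at most $d^{\eps}$ of the vectors;
\item[(b)] the target is not in the real span of any $d-1$ of the vectors.
\end{enumerate}
\end{theorem}

So the sparsest solution of a real linear system is NP-hard to approximate within $d^{1-\eps}$, and within $N^{c}$ for some constant $c>0$. To our knowledge, no polynomial factor was known over the reals. We recall announcements in 2026, beginning with one by OpenAI, of polynomial-factor hardness for the closest vector and binary nearest codeword problems, and have not compared the proofs. Hardness for integer or binary coefficients does not by itself give hardness for real ones.

\paragraph{Earlier ideas that we use.}
Signed combinations of labels, and a recursion of depth $O(\log\log n)$, appear in \cite{DKRS03}. Our main tool is that derivatives tell polynomials apart very efficiently. This is the expansion theorem for multiplicity codes of Kalev and Ta-Shma \cite{KT22}, which builds on \cite{GUV09}; we reprove the version we need. Our gluing argument extends tests for low-degree polynomials and tensor codes \cite{RS97,BS06,Vid15} to signed lists. Agreement tests for lists were also studied in \cite{GK23}. The new point is that, with derivatives, the \emph{whole} recursion costs a factor of only $t^{\eps}\,\mathrm{poly}(n)$ while handling lists of size $t$.

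\section{Preliminaries}
A partition matroid on $[N]$ is given by parts $P_1,\ldots,P_\ell$ and positive capacities $b_a\le |P_a|$. Its bases are the sets with exactly $b_a$ elements in each $P_a$. All capacities in our hard instances equal one.

\paragraph{Geometric interpretation.}
If $M(S)$ is invertible, then $h^\top M(S)^{-1}h$ is the minimum of $\sum_i y_i^2$ over all representations $h=\sum_{i\in S}y_iv_i$. So short representations of the coordinate vectors give an upper bound on $\Aobj(S)$. For lower bounds, every $x\neq0$ satisfies
\begin{equation}\label{eq:lower}
\Aobj(S)\ \ge\ \Eobj(S)\ \ge\ \|x\|_2^2\,/\,x^\top M(S)x .
\end{equation}

\paragraph{Measures.}
A \emph{measure} on a set is a finitely supported real function on it. Its values, called weights, may be negative. We write $|\mu|$ for the \emph{size of the support} of $\mu$. A map $\pi$ sends $\mu$ to the measure $(\pi\mu)(\tau):=\sum_{z:\pi(z)=\tau}\mu(z)$. This operation is linear in $\mu$, and
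\[
|\pi\mu|\le|\mu|,\qquad |\mu+\nu|\le|\mu|+|\nu| .
\]

\paragraph{3-dimensional matching (3-DM).}
The input is a family of triples over a ground set, with incidence matrix $A$. Deciding whether there is a perfect matching is NP-complete \cite{Karp72}. Let $n$ be the number of elements plus the number of triples. We assume that $n$ is large. For any prime $p>n$, a perfect matching exists iff the following $n$ equations have a solution over $\F_p$:
\begin{equation}\label{eq:3dm}
Az=\mathbf 1,\qquad z_i^2=z_i\ \text{ for every triple } i.
\end{equation}

\section{The Reduction and Hardness}

Both hardness results will follow from the next theorem.

\begin{theorem}\label{thm:core}
Fix $\eps\in(0,1)$. Given a 3-DM instance, one can compute in polynomial time an integer $t$ with $n\le t\le n^{O_\eps(1)}$, and a $\{0,\pm1\}$-matrix $U$ whose columns are divided into $K\le t^{\eps}$ nonempty blocks, with the following properties.
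\begin{enumerate}
\item[(i)] Completeness: if there is a perfect matching, some choice of one column from each block sums to zero.
\item[(ii)] Soundness: otherwise, every set of at most $t$ columns is linearly independent.
\end{enumerate}
\end{theorem}

Here is the idea. Each column is a label for one block of a constraint system, so a linear dependency places a measure on the labels of every block. We start with a single block, whose labels are the solutions of \eqref{eq:3dm}. These are too long to enumerate. So we encode them by polynomials, replace the block by many blocks that each see a restriction to a plane, and repeat until the labels have constant length.

For soundness, restrictions must tell apart the $t$ labels in a support. Evaluations need more than $t$ points per axis to do this, so each round would cost a power of $t$. If we record $\sigma$ Taylor coefficients at each point, about $t^{1/\sigma}$ points are enough, and labels become longer by a factor $\sigma^{O(1)}$. We take $\sigma$ to be a small power of the current label length. Then the labels still shrink, and the exponents $1/\sigma$ have a small sum over all rounds.

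\paragraph{Constraint systems.}
Fix an integer $t$ and a prime field $\F=\F_p$. A \emph{system of width $W$} is a bipartite multigraph between \emph{blocks} and \emph{variables}, with no isolated vertices, together with the following data.
\begin{itemize}
\item Each vertex has a label space, which is a vector space over $\F$ of dimension at most $W$.
\item Each block $b$ has at most $W$ equations of degree at most two. The labels that satisfy them form the set $\Sigma_b$.
\item Each edge $e=(b,v)$ has a linear map $\pi_e$ from the label space of $b$ to that of $v$.
\end{itemize}
The system is \emph{satisfiable} if there are labels $z_b\in\Sigma_b$ and $z_v$ with $\pi_ez_b=z_v$ on every edge. It is \emph{$\gamma$-sound} if, for all measures $\mu_b$ on $\Sigma_b$ with $|\mu_b|\le t$, and all measures $\mu_v$ on the label spaces of the variables,
\begin{equation}\label{eq:sound}
\E_{e=(b,v)}|\pi_e\mu_b-\mu_v|\ \ge\ \gamma\E_{e=(b,v)}|\mu_b| .
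\end{equation}
Here $e$ is a uniformly random edge. One round of the reduction is the following lemma.

\begin{lemma}[Shrinking the labels]\label{lem:shrink}
There are absolute constants $C,W_{\min}\ge2$ with the following property. Let $G$ be a system of width $W\ge W_{\min}$, let $\gamma\in(0,1]$, and suppose that
\[
q:=C\,W\,t^{W^{-1/200}}/\gamma\ \le\ p .
\]
In time polynomial in $q$ and the size of $G$, one can construct a system $G'$ of width $W^{3/4}$ with at most $q^{37}$ times as many edges. If $G$ is satisfiable, so is $G'$. If $G$ is $\gamma$-sound, then $G'$ is $(\gamma/C)$-sound.
\end{lemma}

\subsection{The Construction}
We now build $G'$. Until the proof of Lemma~\ref{lem:shrink} is complete, $O(\cdot)$ hides only absolute constants.

\paragraph{From an edge to polynomial identities.}
This step is a standard arithmetization; see, e.g., \cite{BS08}. We need to make sure that all auxiliary data are unique.

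Fix an edge $e=(b,v)$. Write a straight-line program that takes a label $z$ of $b$, and computes $\pi_ez$ and the polynomials defining $\Sigma_b$. It has $O(W^3)$ wires, and each non-input wire is a multilinear function of two earlier wires. Name the wires by points of $H^{12}$, where $H=\{0,\ldots,\kappa-1\}\subset\F$ and $\kappa=O(W^{1/4})$ is the same for all edges. Place the coordinates of $z$ and of $\pi_ez$ on two disjoint lists of positions that do not depend on $e$. Require the unused wires, and the wires holding the defining polynomials, to be zero.

Then there are tables $c_1,\ldots,c_5:H^{36}\to\F$ such that $\zeta:H^{12}\to\F$ is the wire table of a label in $\Sigma_b$ iff
\[
c_1\,\zeta(w)\zeta(w')+c_2\,\zeta(w)+c_3\,\zeta(w')+c_4\,\zeta(w'')+c_5=0
\quad\text{at every }(w,w',w'')\in H^{36}.
\]
Indeed, the definition of wire $w''$ from $w,w'$ is stored at $(w,w',w'')$. The requirement $\zeta(w)=0$ is stored at $(w,w,w)$. All other entries are zero.

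Identify each table with its interpolating polynomial of individual degree less than $\kappa$. Split the indeterminates $X_1,\ldots,X_{36}$ into three groups $X^{(1)},X^{(2)},X^{(3)}$ of twelve. Take unknown polynomials $Q_j(X^{(j)})$ for $j=1,2,3$, and $Q_{\rm in}(X^{(1)})$ and $Q_{\rm out}(X^{(1)})$, all of individual degree less than $\kappa$. Define
\begin{align*}
\Gamma_1&:=c_1Q_1Q_2+c_2Q_1+c_3Q_2+c_4Q_3+c_5,\\
\Gamma_j&:=\mathrm{eq}(X^{(1)},X^{(j)})\,(Q_1-Q_j)\qquad(j=2,3),\\
\Gamma_4&:=Q_{\rm in}-\chi_{\rm in}Q_1,\qquad \Gamma_5:=Q_{\rm out}-\chi_{\rm out}Q_1 .
\end{align*}
Here $\mathrm{eq}$ is the table of equality on $H^{12}$, and $\chi_{\rm in},\chi_{\rm out}$ are the indicators of the two lists of positions.

Each $\Gamma_i$ has individual degree less than $2\kappa$. Let $\omega(X):=\prod_{h\in H}(X-h)$. Divide $\Gamma_i$ by $\omega(X_1)$, divide the remainder by $\omega(X_2)$, and so on. This shows that $\Gamma_i$ vanishes on $H^{36}$ iff
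\begin{equation}\label{eq:identities}
\Gamma_i=\sum_{a=1}^{36}\omega(X_a)\,T_{i,a}
\end{equation}
for polynomials $T_{i,a}$ of degree less than $\kappa$ in each of $X_1,\ldots,X_a$, and less than $2\kappa$ in each other indeterminate. It also shows that the $T_{i,a}$ are unique.

Let $\mathcal P$ be the vector space of all tuples of these $185$ unknown polynomials, subject to their degree bounds. Call a tuple a \emph{solution} for $e$ if it satisfies the five identities \eqref{eq:identities}. By construction, \emph{the solutions are in bijection with $\Sigma_b$}. The solution corresponding to $z$ has
\[
Q_{\rm in}=\enc_1(z),\qquad Q_{\rm out}=\enc_2(\pi_ez),
\]
where $\enc_1$ is injective and depends only on $b$, and $\enc_2$ is injective and depends only on $v$.

\paragraph{Faces and restrictions.}
Let $\eta:=\gamma/(2C_1)$, where the absolute constant $C_1\ge1$ is fixed in \eqref{eq:final} below. Set
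\[
\sigma:=\lceil W^{1/200}\rceil,\qquad \Delta:=\lceil(4t)^{1/\sigma}\rceil,\qquad D:=4\sigma\kappa\Delta,
\]
and choose $Y\subseteq\F$ of size $\lceil72D/\eta\rceil$. If $C$ is large enough, then $|Y|\le q\le p$. Note that $|Y|\ge6\kappa$ and $p>\max(\Delta,2\kappa)$.

For $I\subseteq[36]$ and $y\in Y^{36}$, the \emph{face} $F=F(I,y)$ consists of the points of $Y^{36}$ that agree with $y$ outside $I$. The axes in $I$ are \emph{free}. A face with two free axes is a \emph{plane}, and a face with none is a point. Let $r_F$ denote reduction modulo the ideal
\[
\big((X_a-y_a)^\sigma: a\notin I\big).
\]
A \emph{label on $F$} is an element of $r_F\mathcal P$. It is \emph{legal} for $e$ if it satisfies \eqref{eq:identities} modulo this ideal. For $F'\subseteq F$, the restriction $r_{F'}$ is well defined on labels on $F$, and it preserves legality.

\paragraph{The new system.}
The blocks of $G'$ are the pairs $(e,F)$, where $e=(b,v)$ is an edge of $G$ and $F$ is a plane. The set $\Sigma_{(e,F)}$ consists of the labels on $F$ that are legal for $e$. For each point $y\in F$, this block has three edges:
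\begin{enumerate}
\item an edge to the variable $(e,y)$, which receives the restriction of the whole label to $y$;
\item an edge to the variable $(b,y)$, which receives the restriction of $Q_{\rm in}$ to $y$;
\item an edge to the variable $(v,y)$, which receives the restriction of $Q_{\rm out}$ to $y$.
\end{enumerate}
Legality is a set of quadratic equations on the coefficients of a label. The number of coefficients and the number of equations are both at most $185(2\kappa)^2\sigma^{36}=O(W^{0.68})$. This is at most $W^{3/4}$ once $W_{\min}$ is large. The number of edges grows by the factor $3\binom{36}{2}|Y|^{36}\le q^{37}$.

\subsection{Analysis}
We first show that a random restriction loses almost nothing on a small set of labels. Say that a label in a set $L$ \emph{collides} on a face if another label in $L$ has the same restriction to that face.

\begin{lemma}[Few collisions]\label{lem:isolate}
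Let $L$ be a set of at most $2t$ labels on a face $F$. Obtain $F'$ by fixing some specified free axes of $F$ to independent uniform elements of $Y$. Then the expected number of labels that collide on $F'$ is at most $\eta|L|$. Consequently, every measure $\mu$ on the labels on $F$ with $|\mu|\le2t$ satisfies
\begin{equation}\label{eq:isometry}
\E|r_{F'}\mu|\ \ge\ (1-\eta)|\mu|\ \ge\ |\mu|/2 .
\end{equation}
\end{lemma}

\begin{proof}
Consider first a single axis, with indeterminate $X$. We claim that every nonempty $L$ of size at most $2t$ contains a label that collides for at most $D$ values $y\in Y$.

A label is a vector of polynomials in $X$ of degree less than $2\kappa$. Over the algebraic closure of $\F$, some linear combination of the entries is injective on $L$, and colliding labels have colliding images. So we may assume that $L$ consists of single polynomials.

For a polynomial $\Psi(X,Z_0,\ldots,Z_{\sigma-1})$, write $\Psi[f]:=\Psi(X,f,f',\ldots,f^{(\sigma-1)})$. Consider those $\Psi$ that have degree at most $D/2$ in $X$ and at most $\Delta$ in each $Z_i$. For these, $\Psi[f]$ has degree at most $D$. They form a space of dimension
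\[
(D/2+1)(\Delta+1)^\sigma>2t(D+1).
\]
Hence some nonzero $\Psi$ in this space has $\Psi[f]=0$ for all $f\in L$. Take one of minimum total degree.

Some $Z_i$ occurs in $\Psi$, since $L$ is nonempty. Let $j$ be the largest such index, and write $\Psi_i:=\partial\Psi/\partial Z_i$. As $p>\Delta$, we have $\Psi_j\ne0$. By minimality, $\Psi_j[f]\neq0$ for some $f\in L$. This polynomial has at most $D$ roots.

Let $y$ be a non-root, and suppose that $g\in L\setminus\{f\}$ collides with $f$ at $y$. Then $g-f$ vanishes at $y$ to some exact order $m$ with $\sigma\le m<2\kappa<p$. So $(g-f)^{(i)}$ vanishes to order exactly $m-i$ for $i\le j$. Taylor expansion gives
\[
0=\Psi[g]-\Psi[f]\equiv\sum_{i\le j}\Psi_i[f]\,(g-f)^{(i)}\pmod{(X-y)^{2(m-j)}} .
\]
The term $i=j$ vanishes to order exactly $m-j\ge1$, and all other terms vanish to higher order. This contradiction proves the claim.

Now order $L$ by repeatedly removing a label given by the claim. The number $|L|-|r_{F'}L|$ counts the labels that collide with a later label. So its expectation is at most $D|L|/|Y|$. Fixing up to $36$ axes one after another gives
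\[
\E\big[|L|-|r_{F'}L|\big]\le36D|L|/|Y|\le\eta|L|/2 .
\]
The number of colliding labels is at most $2(|L|-|r_{F'}L|)$, which proves the first statement. For \eqref{eq:isometry}, observe that a label that does not collide keeps its nonzero weight under $r_{F'}$.
\end{proof}

Next, fix an edge $e$ of $G$ and a face $F$ with at least three free axes, and choose three of them. For $i,j,l\in Y$, let $F^1_i$, $F^2_j$ and $F^3_l$ be the faces obtained by fixing the first chosen axis to $i$, the second to $j$, and the third to $l$, respectively. We call these the three \emph{families}.

\begin{lemma}[Gluing]\label{lem:glue}
Suppose that each face $A$ in the three families carries a measure $\mu_A$ on its legal labels, with $|\mu_A|\le t$. For independent uniform $i,j,l\in Y$, let
\[
s:=\E\sum_A|\mu_A|,\qquad \delta:=\E\sum_{\{A,A'\}}|r_{A\cap A'}\mu_A-r_{A\cap A'}\mu_{A'}|,
\]
where the sums run over the faces $F^1_i,F^2_j,F^3_l$ and over their three pairs. Then there is a measure $\mu$ on the legal labels on $F$ with $|\mu|\le t$ and
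\[
\E_i\,|r_{F^1_i}\mu-\mu_{F^1_i}|\le144(\delta+\eta s).
\]
\end{lemma}

\begin{proof}
Call the support of $\mu_A$ the \emph{list} of $A$. Let $A,A'$ be in different families. \emph{Match} a label in the list of $A$ with a label in the list of $A'$ if they have the same weight, they have the same restriction to $A\cap A'$, and neither collides on $A\cap A'$ within its own list. This is a partial matching between the two lists. For a triple $(i,j,l)$, call a label in one of the three lists \emph{closed} if it belongs to a triangle of pairwise matched labels, and \emph{open} otherwise.

\emph{Step 1: few labels are open.}
Fix $(i,j,l)$. Call a label $\tau$ on the triple intersection \emph{spoiled} if two labels in the same list restrict to $\tau$. Also call it spoiled if it is the restriction of a label on some $A\cap A'$ at which $r_{A\cap A'}\mu_A$ and $r_{A\cap A'}\mu_{A'}$ differ.

Suppose that a label $f$ in the list of $A$ restricts to an unspoiled $\tau$. Then $r_{A\cap A'}\mu_A$ gives $r_{A\cap A'}f$ the nonzero weight $\mu_A(f)$, and hence so does $r_{A\cap A'}\mu_{A'}$. So some label in the list of $A'$ agrees with $f$ on $A\cap A'$. It is the only label in that list restricting to $\tau$, and therefore it is matched with $f$. Thus each of the three lists has exactly one label restricting to $\tau$, and these labels are pairwise matched.

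Let $u$ count the labels in the three lists that collide on the triple intersection, and let $u'$ be the sum in the definition of $\delta$. There are at most $u+u'$ spoiled labels, and hence at most $u+3(u+u')$ open labels. By Lemma~\ref{lem:isolate}, $\E u\le\eta s$. So the expected number $\Omega$ of open labels satisfies $\Omega\le4(\delta+\eta s)$.

\emph{Step 2: following the matchings.}
Pick $i_0,j_0\in Y$ at random. For a label $f$ in the list of $F^1_{i_0}$, let $g(j)$ and $h(l)$ be its matches in $F^2_j$ and $F^3_l$. Let $\tilde f(i)$ be the match of $g(j_0)$ in $F^1_i$. Any of these may be undefined. Let $\phi(f)$ be the probability, over $(i,j,l)$, that the following event fails:
\begin{center}
$h(l)$ is defined, and is matched with both $\tilde f(i)$ and $g(j)$.
\end{center}
The event holds if $f$ is closed for $(i_0,j,l)$ and for $(i_0,j_0,l)$, and $g(j_0)$ is closed for $(i,j_0,l)$. Each of these triples is uniformly distributed, and $f\mapsto g(j_0)$ is injective where defined. Hence
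\begin{equation}\label{eq:phi}
\E_{i_0,j_0}\sum_f\phi(f)\le3\Omega .
\end{equation}

\emph{Step 3: one label on $F$ for each good $f$.}
Call $f$ \emph{good} if $\phi(f)\le1/6$, and fix a good $f$. Let $S_1(f)$ be the set of $i$ such that $\tilde f(i)$ is matched with $h(l)$ for at least two thirds of all $l$. Define $S_2(f)$ in the same way using $g(j)$. By Markov's inequality, each of these sets misses at most a fraction $3\phi(f)\le1/2$ of $Y$.

Let $i\in S_1(f)$ and $j\in S_2(f)$. For at least $|Y|/3\ge2\kappa$ values of $l$, both $\tilde f(i)$ and $g(j)$ are matched with $h(l)$, and so they agree on the triple intersection. Their degree in the third axis is less than $2\kappa$. Thus they agree on $F^1_i\cap F^2_j$.

We now interpolate, one of the $185$ components at a time. Its labels on $F$ form a tensor product $E_1\otimes E_2\otimes E$, where $E_1$ and $E_2$ are the spaces of polynomials allowed in the first two chosen axes. For $a=1,2$, let $\Pi_a$ send an element of $E_a$ to the tuple of its restrictions to the points of $S_a(f)$. This map is injective, as $|S_a(f)|\ge2\kappa$. The tuples $\mathbf f=(\tilde f(i))_{i\in S_1(f)}$ and $\mathbf g=(g(j))_{j\in S_2(f)}$ satisfy
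\[
(1\otimes\Pi_2\otimes1)\,\mathbf f=(\Pi_1\otimes1\otimes1)\,\mathbf g .
\]
If $\Lambda$ is a left inverse of $\Pi_2$, then $P_f:=(1\otimes\Lambda\otimes1)\mathbf g$ satisfies $(\Pi_1\otimes1\otimes1)P_f=\mathbf f$.

So we obtain a label $P_f$ on $F$ that restricts to $\tilde f(i)$ for every $i\in S_1(f)$. It is legal: the identities \eqref{eq:identities} have degree less than $2\kappa$ in the first chosen axis, and they hold at $2\kappa$ or more of its values.

\emph{Step 4: the measure.}
Let $\mu$ be the sum, over good $f$, of the point mass at $P_f$ with weight $\mu_{F^1_{i_0}}(f)$. Then $|\mu|\le t$. Let $J_i$ be the set of good $f$ with $i\in S_1(f)$. On $J_i$, the map $f\mapsto\tilde f(i)=r_{F^1_i}P_f$ is a weight-preserving injection into the list of $F^1_i$. Therefore
\[
|r_{F^1_i}\mu-\mu_{F^1_i}|\le\big(|\mu_{F^1_{i_0}}|-|J_i|\big)+\big(|\mu_{F^1_i}|-|J_i|\big).
\]
The two brackets have the same expectation over $i,i_0,j_0$. Every $f$, good or not, lies outside $J_i$ with probability at most $6\phi(f)$. By \eqref{eq:phi}, the right side has expectation at most $36\Omega\le144(\delta+\eta s)$. Some choice of $i_0,j_0$ achieves this bound.
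\end{proof}

Repeated gluing leads from the planes to the whole grid.

\begin{lemma}[Decoding]\label{lem:decode}
Fix an edge $e$ of $G$. Suppose that each plane $F$ carries a measure $\mu_F$ on its legal labels with $|\mu_F|\le t$, and that each point $y$ carries a measure $\nu_y$ on its labels. Let
\[
s:=\E_y|\nu_y|,\qquad\delta:=\E_F\E_{y\in F}|r_y\mu_F-\nu_y| .
\]
Then there is a measure $\mu$ on the solutions for $e$ with $|\mu|\le t$ and $\E_y|r_y\mu-\nu_y|=O(\delta+\eta s)$.
\end{lemma}

\begin{proof}
By induction on $|I|\ge2$, we put a measure $\mu_F$ with $|\mu_F|\le t$ on the legal labels of every face $F$ with free axes $I$, so that
\[
\delta_I:=\E_y|r_y\mu_{F(I,y)}-\nu_y|=O(\delta+\eta s).
\]
For $|I|=2$ we have $\delta_I\le\binom{36}{2}\delta$.

For $|I|\ge3$, choose distinct $a_1,a_2,a_3\in I$. For a uniform point $y$, write $A_m:=F(I\setminus\{a_m\},y)$ and $\delta_m:=\delta_{I\setminus\{a_m\}}$. By \eqref{eq:isometry} and the triangle inequality,
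\[
\E|\mu_{A_m}|\le2(s+\delta_m),\qquad
\E|r_{A_m\cap A_{m'}}\mu_{A_m}-r_{A_m\cap A_{m'}}\mu_{A_{m'}}|\le2(\delta_m+\delta_{m'}).
\]
Apply Lemma~\ref{lem:glue} in every face $F$ with free axes $I$, and average. This gives
\[
\delta_I\le\E|r_{A_1}\mu_{F(I,y)}-\mu_{A_1}|+\delta_1=O(\delta_1+\delta_2+\delta_3+\eta s).
\]
The induction has $34$ steps, so all constants are absolute. For $I=[36]$, the legal labels are the solutions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
The width and size of $G'$ were bounded above. Suppose that $(z_b),(z_v)$ satisfy $G$. Label each $(e,F)$ and $(e,y)$ by the restriction of the solution corresponding to $z_b$. Label $(b,y)$ by $r_y\enc_1(z_b)$, and $(v,y)$ by $r_y\enc_2(z_v)$. These labels satisfy $G'$.

Now let $G$ be $\gamma$-sound. Take measures $\mu_{e,F}$ with $|\mu_{e,F}|\le t$ on the blocks of $G'$, and measures $\nu_{e,y},\nu_{b,y},\nu_{v,y}$ on its variables. Let $\delta$ be the left side of \eqref{eq:sound} for $G'$, and put $s:=\E|\mu_{e,F}|$ and $\theta:=\delta+\eta s$. Expectations below are over a uniform edge $e=(b,v)$ of $G$, a uniform plane $F$, and a uniform $y\in F$.

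Each of the three kinds of edges of $G'$ has average disagreement at most $3\delta$. In particular, $\E|\nu_{e,y}|\le s+3\delta$. Apply Lemma~\ref{lem:decode} to every $e$. We obtain measures $\hat\mu_e$ on the solutions for $e$, with $|\hat\mu_e|\le t$ and
\begin{equation}\label{eq:decoded}
\E|r_y\hat\mu_e-r_y\mu_{e,F}|=O(\theta).
\end{equation}
As solutions are in bijection with $\Sigma_b$, we may regard $\hat\mu_e$ as a measure $\lambda_e$ on $\Sigma_b$ with the same support size. By \eqref{eq:decoded} and \eqref{eq:isometry},
\begin{equation}\label{eq:size}
\E|\lambda_e|\ \ge\ \E|r_y\mu_{e,F}|-O(\theta)\ \ge\ s-O(\theta).
\end{equation}
Projecting \eqref{eq:decoded} to the components $Q_{\rm in}$ and $Q_{\rm out}$ shows that the quantities
\[
\alpha_e:=\E_y|r_y\enc_1\lambda_e-\nu_{b,y}|,\qquad
\beta_e:=\E_y|r_y\enc_2\pi_e\lambda_e-\nu_{v,y}|
\]
both have mean $O(\theta)$.

For a block $b$, set $\mu_b:=\lambda_{e'}$, where $e'$ minimizes $\alpha_{e'}$ among the edges at $b$. For a variable $v$, set $\mu_v:=\pi_{e'}\lambda_{e'}$, where $e'$ minimizes $\beta_{e'}$ among the edges at $v$. The encodings are injective, so \eqref{eq:isometry} gives, for every edge $e=(b,v)$,
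\[
|\lambda_e-\mu_b|\le2\E_y|r_y\enc_1(\lambda_e-\mu_b)|\le4\alpha_e,
\qquad\text{and likewise}\qquad
|\pi_e\lambda_e-\mu_v|\le4\beta_e .
\]
Hence $\E|\pi_e\mu_b-\mu_v|=O(\theta)$, while $\E|\mu_b|\ge s-O(\theta)$ by \eqref{eq:size}. The soundness of $G$ now gives
\begin{equation}\label{eq:final}
\gamma s\le C_1\theta=C_1(\delta+\eta s)
\end{equation}
for an absolute constant $C_1$, which does not depend on $\eta\le1/2$. Since $\eta=\gamma/(2C_1)$, we conclude that $\delta\ge\gamma s/(2C_1)$. Take $C\ge2C_1$.
\end{proof}

\subsection{The recursion and the gap}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $t:=n^{\lceil370/\eps\rceil}$, and find a prime $p\in(t,2t]$ by trial division. Let $G_0$ consist of one block with the equations \eqref{eq:3dm}, joined to one variable with label space $\{0\}$. It has width $n$. If there is a perfect matching, $G_0$ is satisfiable. Otherwise $\Sigma_b$ is empty, and $G_0$ is $1$-sound.

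Choose a constant $W_*\ge W_{\min}$ so large that
\[
\sum_{j\ge0}W_*^{-(4/3)^j/200}\le\eps/74 .
\]
Put $W_l:=n^{(3/4)^l}$, and let $L=O(\log\log n)$ be the first index with $W_L\le W_*$. For $l=0,\ldots,L-1$, obtain $G_{l+1}$ from $G_l$ by Lemma~\ref{lem:shrink}, with $W=W_l$ and $\gamma=C^{-l}$. The parameter $q$ in round $l$ is $q_l=C^{l+1}W_l\,t^{W_l^{-1/200}}$. We have
\[
\prod_{l<L}W_l\le n^4,\qquad \prod_{l<L}C^{l+1}\le C^{L^2}\le n,\qquad\sum_{l<L}W_l^{-1/200}\le\eps/74 .
\]
Therefore
\[
\prod_{l<L}q_l^{37}\le n^{185}\,t^{\eps/2}\le t^{\eps}.
\]
In particular, every $q_l$ is less than $p$, as the lemma requires. The system $G_L$ is built in polynomial time and has $K\le t^\eps$ blocks.

As $G_L$ has constant width, we can list every $\Sigma_b$ in time $p^{O(W_*)}$. If some $\Sigma_b$ is empty, there is no perfect matching, and we output $U=(1)$. Otherwise, $U$ has one column for each pair $(b,z)$ with $z\in\Sigma_b$. A real vector indexed by the columns is then a family of measures $(\mu_b)$. The rows of $U$ express the equations
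\[
(\pi_e\mu_b)(\tau)-(\pi_{e'}\mu_{b'})(\tau)=0,
\]
for all pairs of edges $e=(b,v)$ and $e'=(b',v)$ at a common variable, and all labels $\tau$ of $v$.

If there is a perfect matching, then $G_L$ is satisfiable, and the columns $(b,z_b)$ of a satisfying labeling sum to zero. If there is none, then $G_L$ is $C^{-L}$-sound. Suppose that $(\mu_b)$ is in the kernel of $U$ and has at most $t$ nonzero entries. Let $\mu_v$ be the common value of $\pi_e\mu_b$ over the edges at $v$. The left side of \eqref{eq:sound} is then zero, so every $\mu_b$ is zero.
\end{proof}

This proof only adds and compares weights, so Theorem~\ref{thm:core} holds over every field. Applied to the kernel of $U$, it also gives deterministic NP-hardness, within a polynomial factor, for the minimum distance of a linear code and for the Euclidean shortest vector in a lattice. We make no claim of priority for these two consequences.

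It remains to reduce the dimension to $t$. We use the rank condenser of Gabizon and Raz \cite{GR08}.

\begin{lemma}[Dimension reduction]\label{lem:condense}
Let $U$ be a $\{0,\pm1\}$-matrix with $m$ rows. Let $\alpha:=t!\,m^t+1$, and define $\Phi\in\Z^{t\times m}$ by $\Phi_{ij}:=\alpha^{ij}$. Then any $w\le t$ linearly independent columns of $U$ remain independent in $\Phi U$.
\end{lemma}

\begin{proof}
Let $V$ consist of these columns, and let $\Phi'$ be the first $w$ rows of $\Phi$. Regard $\alpha$ as an indeterminate, and expand $\det(\Phi'V)$ by the Cauchy--Binet formula. The minor of $\Phi'$ on columns $j_1<\dots<j_w$ is of Vandermonde type and has degree $\sum_i i\,j_i$. Among the row bases of $V$, the one chosen greedily from the last row upwards dominates all others coordinatewise. So it alone attains the highest degree, and $\det(\Phi'V)$ is a nonzero integer polynomial. Its coefficients are at most $w!\,m^w$ in absolute value. A nonzero integer root divides the lowest nonzero coefficient, so our value of $\alpha$ is not a root.
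\end{proof}

Apply Theorem~\ref{thm:core} with $\eps/2$, and put $d:=t+1$. Since $n$ is large, $K\le d^\eps-1$. Let $u_1,\ldots,u_N\in\Z^{d-1}$ be the columns of $\Phi U$. They have polynomial bit length, and $N\le d^{O_\eps(1)}$. If there is a perfect matching, some choice of one $u_i$ from each block sums to zero. If there is none, any $d-1$ or fewer of the $u_i$ are linearly independent.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Take the vectors $(1,u_i)\in\Z^d$ and the target $Ke_1$. If there is a perfect matching, the target is a sum of $K$ of the vectors. Conversely, a representation of the target by at most $d-1$ vectors is a nontrivial dependency among at most $d-1$ of the $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:design}]
Fix an integer $c>0$; we rule out the factor $2^{d^c+B}$. As in \cite{BX26}, we create the gap with a large scalar $R$. Let $\beta\ge1$ be an integer bound on the absolute values of the entries of the $u_i$, and set
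\[
Z:=t\,(t!\,\beta^t)^2,\qquad R:=2^{d^c+3}\beta d^2Z .
\]
There are $d-1$ singleton parts $\{e_2\},\ldots,\{e_d\}$. Each of the $K$ blocks gives one further part, consisting of the vectors $v_i:=(1,Ru_i)$ for $i$ in that block. All capacities are one. The instance has polynomial size, and $2^B\le4R\beta$.

If there is a perfect matching, some base $S$ contains $K$ vectors $v_i$ with sum $Ke_1$. It also contains $e_2,\ldots,e_d$. By the geometric interpretation,
\[
\Eobj(S)\le\Aobj(S)\le1/K+(d-1)\le d .
\]

Now suppose that there is no perfect matching, and let $S$ be an output of type (a) or (b). It contains at most $d-1$ distinct vectors $v_i$, since both $Kd^{1-\eps}$ and $K+d-d^\eps$ are at most $d-1$. No vector is repeated more than $d$ times.

The corresponding $u_i$ are linearly independent. By Cramer's rule, some $z\in\R^{d-1}$ with $\|z\|_2^2\le Z$ has $\langle z,u_i\rangle=1$ for all of them. The vector $x:=(1,-z/R)$ is orthogonal to every $v_i$ in $S$, and hence $x^\top M(S)x\le dZ/R^2$. By \eqref{eq:lower},
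\[
\Aobj(S)\ge\Eobj(S)\ge\frac{R^2}{dZ}=2^{d^c+3}R\beta d>2^{d^c+B}\,d .
\]
So comparing the cost of the algorithm's output with $2^{d^c+B}d$ decides 3-DM.
\end{proof}

\section{An Algorithm with $d$ Extra Vectors}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Write $M(x):=\sum_ix_iv_iv_i^\top$. The relaxation of either objective to vectors $x\in[0,1]^N$ with $x(P_a)=b_a$ for all $a$ is a semidefinite program. Compute a feasible $x$ of cost at most $2\,\mathrm{OPT}$.

Keeping $M(x)$ fixed, move to a vertex of the resulting polytope. Let $J$ be the set of fractional coordinates. A part that meets $J$ meets it at least twice, so $|J|\le\binom{d+1}{2}+|J|/2$. Thus $|J|\le2d^2$. Let $S$ be any base containing $S_1:=\{i:x_i=1\}$.

Next, find a barycentric spanner $T\subseteq J$ \cite{AK08}. Start with any basis $T$ of the span of $\{v_i:i\in J\}$. While some $v_i$ with $i\in J$ has a coefficient of absolute value more than $2$ in this basis, exchange it for the corresponding basis vector. Each exchange doubles the volume of the basis, so there are polynomially many exchanges.

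At the end, $|T|\le d$, and Cauchy--Schwarz gives $v_iv_i^\top\preceq4d\,M(T)$ for all $i\in J$. Therefore
\[
M(x)\preceq M(S_1)+8d^3M(T)\preceq8d^3M(S\cup T),
\]
and $S\cup T$ has cost at most $16d^3\cdot\mathrm{OPT}$. Finally, each element of $T$ lies in some base, so $S\cup T$ is contained in a union of $d+1$ bases.
\end{proof}

\section{Declaration of Generative AI Use}
The results and the text of this paper were produced by an AI model. The proofs have not been independently refereed.

\end{document}
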